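\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[round]{natbib}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\RLB}{\mathrm{rlb}}
\newcommand{\OPT}{\mathrm{opt}}
\newcommand{\SOL}{\mathrm{sol}}
\newcommand{\LP}{\mathrm{lp}}

\title{Approximating Asymmetric Unsplittable Capacitated Vehicle Routing: Ratio 5.9 via Direct LP Rounding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the unsplittable capacitated vehicle routing problem (CVRP), customers must be served from a depot by tours of bounded load, each customer by a single tour, at minimum total cost. We study asymmetric metrics. Zhao and Xiao obtained an approximation ratio of about $\alpha+1.647$, where $\alpha$ is the ratio for the asymmetric traveling salesman problem (ATSP). With the best published value of $\alpha$, this is about $13.91$. We give a deterministic polynomial-time $5.9$-approximation for arbitrary capacity. The guarantee holds relative to the standard two-index linear program (LP). First, we round an LP with inflated demands so that savings in the cost of visiting the customers pay for all additional returns to the depot. This gives the ratio $6$. Second, we average over two scaling parameters to reach $5.9$. The same method gives the ratio $5.844$ for the splittable and unit-demand variants, and for the ATSP itself.
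\end{abstract}

\section{Introduction}\label{sec1}

The capacitated vehicle routing problem (CVRP), introduced by \citet{DR59}, models deliveries from a depot $r$ to a set $V$ of $n$ customers. Each customer has a demand, and travel costs satisfy the triangle inequality. A solution is a collection of tours through $r$ that deliver all demands, where no tour carries more than the vehicle capacity. We want a solution of minimum cost. The \emph{unsplittable} variant requires each demand to be delivered by one tour, while the \emph{splittable} variant allows it to be divided. In the \emph{unit-demand} variant, all demands equal $1$ and the capacity is an integer.

The classical approach computes a traveling salesman (TSP) tour and then cuts it into pieces. Let $\alpha$ be the approximation ratio of the first step. The iterated tour partition (ITP) algorithm of \citet{HR85} has ratio $\alpha+1$ for the splittable and unit-demand variants, and its adaptation by \citet{AG87} has ratio $\alpha+2$ for the unsplittable variant. \citet{FMRS25} lowered the latter to $\alpha+1+\ln 2+\varepsilon$, and \citet{EW26} reached $\alpha+1.659$. Using factor-revealing linear programs (LPs), \citet{ZX26a} obtained expected ratios of about $\alpha+1.647$ for general capacity and $\alpha+1.548$ for fixed capacity, with nearly the same deterministic bounds.

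\paragraph{The Asymmetric CVRP.}
The results of \citet{ZX26a} are proved for asymmetric costs, which is also our setting. Here $\alpha$ is the ratio for the asymmetric TSP (ATSP). \citet{STV20} found the first constant, and \citet{TV22,TV25} reduced it to $22+\varepsilon$ and $17+\varepsilon$. \citet{Vyg26} obtained $14.7$, and \citet{HY26} recently obtained about $12.261$. The best previous ratios for the asymmetric unsplittable CVRP are therefore about $13.91$ for general capacity and $13.81$ for fixed capacity. For the other two variants, the ratio is about $13.26$.

\subsection{Other Related Work}

For symmetric costs, \citet{BTV23} showed that a cheaper TSP tour can be found when cutting the tour is expensive. \citet{ZX26b} gave a much stronger trade-off of this kind through matroid parity. It yields the ratio $2$ for splittable demands and $2+\ln2+\varepsilon$ for unsplittable demands. \citet{Wan26} improved the latter to $\frac52$. These algorithms use symmetry, and our results do not improve on them in the symmetric case.

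\subsection{Our Contributions}

Our main result, Theorem~\ref{thm:main}, is a deterministic polynomial-time \textbf{$5.9$-approximation for the asymmetric unsplittable CVRP with arbitrary capacity}. It also bounds the integrality ratio of the two-index LP by $5.9$. For the ATSP, our method gives $5.844$ (Theorem~\ref{thm:atsp}). Even this value of $\alpha$ would give only about $7.49$ in the bound of \citet{ZX26a}. Our additive loss over it is less than $0.06$.

\paragraph{Paying for the Returns to the Depot.}
We solve the LP with all demands multiplied by a factor $\lambda\ge1$. Its dual solution is a weighted laminar family, whose sets are \emph{light} or \emph{heavy} according to their demand. The expensive part of the rounding is charged only to light sets that are missed by an initial collection of walks through the depot. If the demand is far from the depot, then either the heavy sets carry much of the dual value, or these walks meet light sets of large weight. Both cases give a saving. For $\lambda=\frac32$, it pays for the whole tour partitioning step, once that step is refined to give a discount to one customer per walk.

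\paragraph{Connecting the Customers by One Circulation.}
We repeatedly choose a long path in a strongly connected component and delete the light sets that it meets. We then reroute a multiple of the LP solution so that a single integral circulation attaches every path to an earlier one. Together with the previous idea, this gives the ratio $6$ (Theorem~\ref{thm:six}).

\paragraph{Further Improvements via Averaging.}
Varying the multiple of the LP solution makes the rerouting cheaper on average. Varying $\lambda$ as well, and comparing the LP values, gives the ratio $5.9$.

Several ingredients come from earlier work. Laminar duals and backbones were used for the ATSP by \citet{STV20}, and Lemma~\ref{lem:split} is a variant of their witness flows. Strongly connected dual sets, nice paths, and the use of a longest nice path as a backbone follow \citet{TV22}. Sending one unit of flow through a new node before rounding is an idea of \citet{Sve15}. Our partitioning lemma refines the $\delta$-tank lemma of \citet{FMRS25}. The general plan of trading tour cost against partitioning cost is due to \citet{BTV23}.

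\subsection{Paper Organization}

Section~\ref{sec2} describes the LP and its dual. Section~\ref{sec3} develops the algorithm and proves the ratio $6$. Section~\ref{sec4} contains the averaging arguments, and Section~\ref{sec5} lists open questions. Two lemmas, marked with ``*'', adapt standard arguments and are proved in the appendix.

\section{Preliminaries}\label{sec2}

An instance consists of the complete digraph on $\Omega=V\cup\{r\}$, rational arc costs $c\ge0$ satisfying the triangle inequality, and rational demands. We scale the capacity to $1$, so that $d_v\in[0,1]$ for all $v\in V$. We allow zero demands, which makes the ATSP the special case $d=0$. A tour may be any closed walk through $r$ together with a set of customers on it whose total demand is at most $1$, since other visits can be shortcut. Let $\OPT$ be the optimal cost, and define
\[
\Delta_v\coloneqq c(r,v)+c(v,r),\qquad \RLB\coloneqq\sum_{v\in V}d_v\Delta_v .
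\]

We write $\delta^-(S)$ and $\delta^+(S)$ for the arcs entering and leaving $S$, and $s^+$ for $\max\{s,0\}$. Functions are extended to sets and walks by summation. A \emph{circulation} is a nonnegative arc vector $x$ with equal inflow and outflow at each vertex, and its cost is $c(x)=\sum_ec(e)x(e)$. An arc multiset is \emph{Eulerian} if its incidence vector is a circulation. We use the max-flow min-cut theorem and the integrality of minimum-cost flows with integral bounds on arcs and nodes.

For a rational constant $\lambda\ge1$, let
\begin{equation}\label{eq:lp}
\LP(\lambda)\coloneqq\min\bigl\{c(x):\ x\text{ is a circulation},\ \ x(\delta^-(S))\ge\max\{1,\lambda d(S)\}\ \ \forall\,\emptyset\ne S\subseteq V\bigr\}.
\end{equation}
The case $\lambda=1$ is the \emph{two-index LP}.

\begin{lemma}\label{lem:lb}
We have $\LP(1)\le\OPT$ and $\LP(\lambda)\ge\lambda\cdot\RLB$.
\end{lemma}
\begin{proof}
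In any solution, even a splittable one, at least $\max\{1,d(S)\}$ tours enter $S$. This proves the first bound. If $x$ is feasible for \eqref{eq:lp}, then by the max-flow min-cut theorem there is a flow $g\le x$ that simultaneously sends $\lambda d_v$ units from $r$ to every $v\in V$. The flow $x-g$ sends the same amounts back. Decomposing both flows into paths and cycles gives $c(x)\ge\lambda\cdot\RLB$.
\end{proof}

A family of sets is \emph{laminar} if any two members are nested or disjoint.

\begin{lemma}[*]\label{lem:dual}
In polynomial time, one can compute an optimal solution $x$ of \eqref{eq:lp}, with support digraph $G$, and a laminar family $\cL\cup\cH$ of nonempty subsets of $V$ with weights $y_S>0$, such that:
\begin{enumerate}
\item[(a)] each $L\in\cL$ has $x(\delta^-(L))=1\ge\lambda d(L)$, and each $H\in\cH$ has $x(\delta^-(H))=\lambda d(H)>1$;
\item[(b)] $G[L]$ is strongly connected for each $L\in\cL$;
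\item[(c)] under the lengths $\ell(e)\coloneqq\sum_{S:\,e\in\delta^-(S)}y_S$, every circulation in $G$ has length equal to its cost;
\item[(d)] the numbers $w\coloneqq\sum_{L\in\cL}y_L$ and $h\coloneqq\sum_{H\in\cH}y_Hd(H)$ satisfy $\LP(\lambda)=w+\lambda h$, and $\LP(\lambda')\ge w+\lambda'h$ for all $\lambda'\ge1$.
\end{enumerate}
\end{lemma}

We call the sets in $\cL$ \emph{light} and those in $\cH$ \emph{heavy}. By (a), no light set contains a heavy set. A path is \emph{nice} if, for each light set, the vertices of the path in that set are consecutive. A single vertex is a nice path.

\begin{lemma}[*]\label{lem:nice}
Let $W\subseteq V$ be such that $G[W]$ is strongly connected and $\cL\cup\{W\}$ is laminar. For any $u,v\in W$, a nice $u$--$v$ path in $G[W]$ can be found in polynomial time.
\end{lemma}

Let $\cF$ be the laminar family consisting of $\Omega$, the light sets, and all singletons of $\Omega$. Its members with at least two vertices are called \emph{cells}. The \emph{children} of a cell are the maximal members of $\cF$ properly contained in it, and they partition the cell. Every child induces a strongly connected subgraph of $G$. It is also contained in or disjoint from each heavy set.

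\begin{lemma}\label{lem:split}
Let $L$ be a cell and $t\in L$, with $t=r$ if $L=\Omega$. In polynomial time, one can write $x=g+f$ with $g,f\ge0$ such that:
\begin{enumerate}
\item[(a)] $g$ vanishes on $\delta^-(L)$, and $f$ vanishes on $\delta^+(L)$;
\item[(b)] within $G[L]$, no arc with $g>0$ leaves a heavy set, and no arc with $f>0$ enters one;
\item[(c)] $g(\delta^+(W))\le g(\delta^-(W))$ and $f(\delta^-(W))\le f(\delta^+(W))$ for all $W\subseteq L\setminus\{t\}$.
\end{enumerate}
For $L=\Omega$, the flow $g$ sends $\lambda d_v$ units from $r$ to every $v\in V$, and $f$ sends them back.
\end{lemma}
\begin{proof}
For $L=\Omega$, take $g$ from the proof of Lemma~\ref{lem:lb}. Then (a) is vacuous. For all $W\subseteq V$,
\[
g(\delta^-(W))-g(\delta^+(W))=\lambda d(W)=f(\delta^+(W))-f(\delta^-(W)),
\]
which gives (c). If $W$ is heavy, the middle term equals $x(\delta^-(W))$. This forces $g=x$ on $\delta^-(W)$ and $g=0$ on $\delta^+(W)$, which gives (b).

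For a light set $L$, let $f\le x$ be an $r$--$t$ flow of value $1$. It exists by the constraints of \eqref{eq:lp}. Since $x(\delta^-(L))=1$, we have $f=x$ on $\delta^-(L)$ and $f=0$ on $\delta^+(L)$, which gives (a). No arc of $G[L]$ enters or leaves a heavy set, so (b) holds. Both flows are conserved on $L\setminus\{t\}$, so (c) holds.
\end{proof}

\section{A Rounding Framework for the Unsplittable CVRP}\label{sec3}

The algorithm chooses some walks through the depot, extends them to visit all customers, and cuts them into tours. We describe the last step first, because its cost guides the choice of the walks.

\subsection{Tour Partitioning with a Marked Customer}

For $s\in[0,1]$, define
\[
\omega(s)\coloneqq\min\bigl\{1,\ \tfrac32s+\tfrac32(s-\tfrac13)^+\bigr\},\qquad
\omega^*(s)\coloneqq\min\bigl\{1,\ 3(s-\tfrac13)^+\bigr\}.
\]
We have $\omega^*\le\omega$ and
\begin{equation}\label{eq:omega}
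(1-s)\,\omega(s)+s\,\omega^*(s)\le\tfrac32s .
\end{equation}
Indeed, on $[0,\frac13]$, $[\frac13,\frac12]$, $[\frac12,\frac23]$ and $[\frac23,1]$, the left-hand side equals $\frac32s(1-s)$, $\frac12(5s-1)$, $\frac32s+(3s-2)(s-\frac12)$ and $1$, respectively.

The charge $\omega$ comes from the method of \citet{FMRS25} with one third of each vehicle held in reserve. We observe that one reserve per walk can be kept for a customer of our choice.

\begin{lemma}\label{lem:part}
Let $Z$ be a closed walk starting at $r$, and let $U$ be a set of customers on $Z$, at most one of which is marked. In polynomial time, one can serve $U$ by tours of total cost at most
\[
c(Z)+\sum_{u\in U\text{ unmarked}}\omega(d_u)\Delta_u+\sum_{v\in U\text{ marked}}\omega^*(d_v)\Delta_v .
\]
\end{lemma}
\begin{proof}
First serve each unmarked customer of demand at least $\frac12$ by a tour of its own. Do the same for the marked customer if its demand is at least $\frac23$. The corresponding terms in the bound pay for these tours.

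Fix one visit of $Z$ to each remaining customer. In the order of these visits, represent the customers by consecutive intervals on a line. An unmarked customer $u$ gets length $d_u$, and the marked customer $v$ gets length $(d_v-\frac13)^+$. Choose $\xi\in[0,\frac23)$ uniformly, and cut the line into \emph{windows} at the points $\xi+\frac23\mathbb Z$. Almost surely no cut point is an endpoint of an interval. Each interval is cut at most once, with probability $\frac32$ times its length.

An uncut customer is assigned to the window containing it. A cut customer is handled as follows. If no marked customer remains, all customers count as preceding $v$.
\begin{itemize}
\item If it precedes $v$ and at most $\frac13$ of its demand lies to the right of the cut, it joins the left window.
\item If it follows $v$ and at most $\frac13$ of its demand lies to the left of the cut, it joins the right window.
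\item Otherwise, and in particular if it is $v$, it gets a tour of its own.
\end{itemize}
Here $\frac13$ is measured in units of vehicle capacity. A window used by the first rule lies to the left of $v$, and one used by the second rule lies to the right of $v$. Hence each window receives at most one customer that is cut or marked. Its load is at most $\frac23+\frac13=1$.

At every cut customer $u$, insert the detour $(u,r,u)$ into $Z$, at cost $\Delta_u$. This splits $Z$ into one tour per window, visiting all customers assigned to that window. The expected extra cost is $(\frac32d_u+\frac32(d_u-\frac13)^+)\Delta_u$ for an unmarked $u$, and $2\cdot\frac32(d_v-\frac13)^+\Delta_v$ for $v$. The outcome changes at only $O(n)$ values of $\xi$, so we can try all outcomes.
\end{proof}

\subsection{The Depot Walks}

From now on, we fix the objects given by Lemma~\ref{lem:dual}.

\begin{lemma}\label{lem:walks}
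Let $C\ge2$ be a rational constant. In polynomial time, one can compute closed walks $Z_1,\dots,Z_m$ in $G$ starting at $r$, and a customer $v_j$ on each $Z_j$, with the following property. Let $B$ be the concatenation of the walks, with $B=(r)$ if $m=0$. Let $w_B$ be the total weight of the light sets that meet $B$, and let $M=\{v_1,\dots,v_m\}$. Then
\begin{equation}\label{eq:walks}
c(B)-Cw_B+\sum_{v\in V\setminus M}\omega(d_v)\Delta_v+\sum_{v\in M}\omega^*(d_v)\Delta_v
\le \tfrac C2\lambda h+\Bigl(\tfrac32-\bigl(\tfrac C2-1\bigr)\lambda\Bigr)\RLB .
\end{equation}
\end{lemma}
\begin{proof}
Let $\sigma_v$ be the total weight of the heavy sets containing $v$, so that $h=\sum_vd_v\sigma_v$. For $N\in\mathbb R_{\ge0}^V$, define
\[
\Phi(N)\coloneqq\sum_{v\in V}N_v\Bigl(\tfrac C2\sigma_v-\bigl(\tfrac C2-1\bigr)\Delta_v\Bigr)
+\sum_{v\in V}\Bigl(\omega(d_v)-\min\{1,N_v\}\bigl(\omega(d_v)-\omega^*(d_v)\bigr)\Bigr)\Delta_v .
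\]
By \eqref{eq:omega} and $\min\{1,\lambda d_v\}\ge d_v$, the value $\Phi(\lambda d)$ is at most the right-hand side of \eqref{eq:walks}. Moreover, $\Phi$ is affine on the box $\lfloor\lambda d_v\rfloor\le N_v\le\lceil\lambda d_v\rceil$.

Take $g$ and $f$ from Lemma~\ref{lem:split} for the cell $\Omega$. Contract every child $X$ of $\Omega$ in $G$, and make two copies of the result, with nodes $X^1$ and $X^2$. For each customer $v\in X$, add a \emph{turning arc} from $X^1$ to $X^2$. Put $g$ on the first copy, $f$ on the second copy, and $\lambda d_v$ on the turning arc of $v$. This is a flow from $\{r\}^1$ to $\{r\}^2$. If $X$ is light, the flow through $X^1$ is $g(\delta^-(X))\le1$, and the flow through $X^2$ is $f(\delta^+(X))\le1$.

By minimum-cost flow integrality, we can find an integral flow that obeys these unit node capacities, and whose turning values $N$ lie in the above box and satisfy $\Phi(N)\le\Phi(\lambda d)$. Decompose it into paths and cycles. Discard the cycles, which contain no turning arc. Each path has exactly one turning arc, and we let $v_j$ be its customer.

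To obtain $Z_j$, replace each node $X^i$ of the path by a nice path in $G[X]$ between the original endpoints of the adjacent arcs. Both endpoints of the turning arc are taken to be $v_j$. By Lemma~\ref{lem:split}(b), the part of $Z_j$ before the turn leaves no heavy set, and the part after the turn enters none. Heavy sets therefore contribute exactly $\sigma_{v_j}$ to $\ell(Z_j)$.

Each light set lies in a light child $X$ of $\Omega$, and at most two nice paths were inserted in $X$. Each of them, together with the preceding arc, enters the light set at most once. With Lemma~\ref{lem:dual}(c) and the triangle inequality, we get
\[
\sum_vN_v\Delta_v\le c(B)\le\sum_vN_v\sigma_v+2w_B .
\]
It follows that
\[
c(B)-Cw_B\le\tfrac C2\sum_vN_v\sigma_v-\bigl(\tfrac C2-1\bigr)c(B)\le\sum_vN_v\Bigl(\tfrac C2\sigma_v-\bigl(\tfrac C2-1\bigr)\Delta_v\Bigr).
\]
Since $M=\{v:N_v\ge1\}$, the left-hand side of \eqref{eq:walks} is at most $\Phi(N)$.
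\end{proof}

\subsection{Connecting the Remaining Customers}

A \emph{completion} is an Eulerian multiset $F$ of arcs of $G$ such that the arcs of $B$ and $F$ together connect all of $\Omega$. We construct one by choosing a collection of paths and then attaching them to one another.

\paragraph{Components.}
Let $G^+$ consist of the arcs of $G$ that leave no heavy set, and let $G^-$ consist of those that enter no heavy set. A closed walk enters a set if and only if it leaves it. Hence, for $Y\subseteq V$, the digraphs $G^+[Y]$ and $G^-[Y]$ have the same strongly connected components. We call their vertex sets the \emph{components of $Y$}. Each component is contained in or disjoint from every heavy set.

If $Y$ is a union of children of a cell, then so is every component $W$ of $Y$. Using Lemma~\ref{lem:nice}, fix a nice path in $G[W]$ for each ordered pair of vertices of $W$. Let $P_W$ be a longest of these paths, with ties broken in a fixed way, and let $D_W\coloneqq\ell(P_W)$. Below, every nice path in $W$ is one of these fixed paths, so it has length at most $D_W$.

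\paragraph{Backbones.}
We assign to each member of $\cF$ a walk that meets it, called its \emph{backbone}. The backbone of $\Omega$ is $B$. We process the cells from larger to smaller, and treat a cell $L$ as follows.
\begin{enumerate}
\item The children that meet the backbone of $L$ inherit this backbone. We call them \emph{initial}. Let $Y$ be the union of the other children.
\item While $Y\neq\emptyset$, pick a component $W$ of $Y$. Give the backbone $P_W$ to all children that meet $P_W$, and delete these children from $Y$.
\end{enumerate}
Let $\cW_L$ be the family of components picked for $L$, and let $\cW=\bigcup_L\cW_L$. Deleting vertices from one component does not affect the others, so the result does not depend on the order of the picks. Each singleton on $P_W$ gets the backbone $P_W$, and hence $|\cW|\le n$.

\begin{lemma}\label{lem:sum}
We have $\sum_{W\in\cW}D_W\le w-w_B$.
\end{lemma}
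\begin{proof}
Let $W\in\cW_L$. The path $P_W$ enters no heavy set, and it enters each light set at most once. A light set that it enters lies in a child of $L$ and meets $P_W$, so by inheritance its backbone is $P_W$. Thus $D_W$ is at most the weight of the light sets with backbone $P_W$. Each light set has only one backbone, and those that meet $B$ have backbone $B$.
\end{proof}

For each cell $L$, take $g$ and $f$ from Lemma~\ref{lem:split}, with $t$ on the backbone of $L$. Then $t$ lies in an initial child, so Lemma~\ref{lem:split}(c) applies to every $W\in\cW_L$. Define $g_W\coloneqq g(\delta^-(W))$ and $f_W\coloneqq f(\delta^+(W))$. We have
\begin{equation}\label{eq:gf}
g_W+f_W\ge g(\delta^+(W))+f(\delta^+(W))=x(\delta^+(W))\ge1 .
\end{equation}
Let $\psi(s)\coloneqq s$ for $0\le s<1$, and $\psi(s)\coloneqq0$ for $s\ge1$.

\begin{lemma}\label{lem:complete}
Given a rational $\kappa\ge2$, one can compute in polynomial time a completion of cost at most
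\begin{equation}\label{eq:complete}
\kappa\,c(x)+\sum_{W\in\cW}\bigl(3+2\psi(\kappa g_W)\bigr)D_W .
\end{equation}
One can also compute a completion satisfying the same bound with $f_W$ in place of $g_W$.
\end{lemma}
\begin{proof}
We maintain a fractional circulation in an auxiliary network. Its nodes are the vertices of $\Omega$ and some new nodes called \emph{gates}. Each node has a \emph{location} in $\Omega$, and a vertex is located at itself. The arcs of the network are called \emph{links}. Each link has a flow value and represents a walk in $G$ from the location of its tail to the location of its head. Its length is the length of that walk. We may split a link into parallel links and divide its value among them.

Initially, each arc $e$ of $G$ is a link of value $\kappa x(e)$. This circulation has length $\kappa c(x)$.

\paragraph{Operations.}
We use three operations on a component $W$. New links take the value of the links they replace, so flow conservation is preserved.
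\begin{itemize}
\item \emph{Entry gate.} Take links of total value $1$ with heads in $W$. Create a gate $z_W$ located at the last vertex of $P_W$, and replace each chosen link $(a,b)$ by $(a,z_W)$ and $(z_W,b)$. The first link represents the old walk, then a nice path from $b$ to the start of $P_W$, and then $P_W$. We call it an \emph{attaching link}. The second link represents a nice path back to $b$.
\item \emph{Exit gate.} Take links of total value $1$ with tails in $W$. Create a gate $z_W$ located at the first vertex of $P_W$, and replace each chosen link $(a,b)$ by $(a,z_W)$ and $(z_W,b)$. The first link represents a nice path. The second is the attaching link. It represents $P_W$, then a nice path to $a$, and then the old walk.
\item \emph{Bypass.} Take links $(a,b)$ and $(a',b')$ of equal value with $b,a'\in W$. Replace them by $(a,b')$ and $(a',b)$. The first link joins the two old walks by a nice path from $b$ to $a'$. The second represents a nice path from $a'$ to $b$. We call it a \emph{return link}.
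\end{itemize}
A gate increases the length of the circulation by at most $3D_W$. A bypass increases it by at most $2D_W$ per unit of value.

Each arc of $G$ joins two different children of exactly one cell. When processing a cell $L$, we change only links that originate from such arcs of $L$, so different cells do not interfere. In the two phases below, we consider only these links. Split each of them into a \emph{green} link of value $\kappa g(e)$ and a \emph{red} link of value $\kappa f(e)$. Attaching links and return links have no color and are never changed. All other new links inherit the color of the links they replace.

At the start, the initial children of $L$ are \emph{settled}. When the gate $z_W$ is created, the children meeting $P_W$ become settled. In particular, every gate is located in a settled child.

\paragraph{Phase 1.}
Let $Y$ be the union of the unsettled children. We maintain the following invariant, which holds initially.
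\begin{quote}
The links of arcs with both ends in $Y$ are unchanged. Every other green link with head in $Y$ has its tail located in a settled child. These other links bring to each $b\in Y$ the total value $\kappa\sum_{a\in L\setminus Y}g(a,b)$.
\end{quote}
While $Y\ne\emptyset$, pick a component $W$ of $Y$ that no arc of $G^+[Y]$ enters. By Lemma~\ref{lem:split}(a) and (b), every arc of $\delta^-(W)$ with $g>0$ starts in $L\setminus Y$. So the green links entering $W$ have total value $\kappa g_W$, and their tails are located in settled children.

\textbf{Case 1: $\kappa g_W\ge1$.} Create an entry gate from one unit of these links. Delete the newly settled children from $Y$.

\textbf{Case 2: $\kappa g_W<1$.} By Lemma~\ref{lem:split}(c), the green links from $W$ to $Y\setminus W$ have total value at most $\kappa g_W$. After splitting links, pair each of them with a green link of the same value entering $W$, and apply a bypass to each pair. This adds length at most $2\kappa g_WD_W$. Delete all of $W$ from $Y$, and call $W$ \emph{postponed}.

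In both cases, the green inflow of each vertex remaining in $Y$ is unchanged. Every green link that now enters $Y$ from outside has its tail located in a settled child. Hence the invariant is maintained.

\paragraph{Phase 2.}
Now let $Y$ be the union of the postponed sets. Its components are exactly these sets. Indeed, consider a component of $Y$ and the earliest postponed set $W^*$ that it meets. The whole component was still present when $W^*$ was postponed, so it equals $W^*$.

Phase~1 changed no red link, and no link of an arc with both ends in the same postponed set. Recolor the latter links red. Define $f'(e)=x(e)$ if both ends of $e$ lie in the same postponed set, and $f'(e)=f(e)$ otherwise. Like $f$, the vector $f'$ vanishes on $\delta^+(L)$, and within $G[L]$ it is supported on $G^-$. We maintain the following invariant. It holds initially, since all children outside $Y$ are settled.
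\begin{quote}
The red links of arcs with both ends in $Y$ are unchanged. Every other red link with tail in $Y$ has its head located in a settled child. These other links take from each $a\in Y$ the total value $\kappa\sum_{b\in L\setminus Y}f'(a,b)$.
\end{quote}
While $Y\neq\emptyset$, pick a component $W$ of $Y$ that no arc of $G^-[Y]$ leaves. Let $W^*$ be the postponed set containing $W$. All red links leaving $W$ have heads located in settled children. Their total value is
\[
\kappa f'(\delta^+(W))\ge\kappa x(\delta^+(W))-\kappa g(\delta^+(W^*))\ge\kappa-\kappa g_{W^*}>\kappa-1\ge1 .
\]
Create an exit gate from one unit of these links, and delete the newly settled children from $Y$. The red outflow of each remaining vertex is unchanged, and the invariant is maintained.

\paragraph{Rounding.}
Together, the two phases carry out the backbone construction for $L$ in a particular order. After all cells have been processed, every $W\in\cW$ therefore has exactly one gate. It was postponed at most once, and only if $\kappa g_W<1$. So the circulation has length at most \eqref{eq:complete}, and it sends exactly one unit through each gate.

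Compute a minimum-length integral circulation in the final network that sends exactly one unit through each gate. Its length is at most \eqref{eq:complete}. Decompose it into cycles and discard those without a gate, so that at most $n$ remain. Let $F$ be the multiset union of the walks represented by their links. Then $F$ is Eulerian, and $c(F)=\ell(F)$ by Lemma~\ref{lem:dual}(c).

\paragraph{Connectivity.}
All links entering an entry gate, and all links leaving an exit gate, are attaching links. Hence, for every $W\in\cW_L$, the multiset $F$ contains a walk that includes $P_W$ and a vertex of a child of $L$ settled before $z_W$ was created. In particular, each backbone is a connected subgraph of $B\cup F$.

We show by induction on $|L|$ that every vertex of $L\in\cF$ is connected in $B\cup F$ to the backbone of $L$. A singleton lies on its backbone. If $L$ is a cell, then by induction all vertices of each child are connected to that child's backbone. Consider the children in the order in which they were settled. An initial child has the same backbone as $L$. The backbone of any other child is connected to a vertex of an earlier child. This proves the claim for $L$. Taking $L=\Omega$ shows that $F$ is a completion.

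\paragraph{Running Time and Reversal.}
There are at most $2n$ steps in all phases together. Selecting one unit for a gate splits at most one link. Greedily pairing $i$ incoming links with $j\ge1$ outgoing links gives fewer than $i+j$ pairs. Thus the number of green links with head in $Y$ in Phase~1, and of red links with tail in $Y$ in Phase~2, grows by at most one per step. Each step extends a walk by $O(n)$ arcs and only adds or subtracts values. The construction therefore takes polynomial time.

For the second bound, reverse all arcs and walks while keeping their lengths. Exchange $g$ with $f$, and $G^+$ with $G^-$. Properties (a)--(c) of Lemma~\ref{lem:split} are preserved, and $f_W$ takes the role of $g_W$. Apply the construction and reverse its output.
\end{proof}

\subsection{The Algorithm and a Simple Parameter Choice}

Let $\cK$ consist of the number $2$ and all finite values $1/g_W$ and $1/f_W$ that exceed $2$. Algorithm~\ref{alg} tries every $\kappa\in\cK$, although this subsection uses only $\kappa=2$.

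\begin{algorithm}[ht]
\caption{\textsc{Round}$(\lambda,C)$}\label{alg}
\begin{algorithmic}[1]
\Require An instance of the unsplittable CVRP and constants $\lambda\ge1$, $C\ge2$.
\Ensure A feasible solution.
\State Compute $x$, $\cL$, $\cH$ and $y$ by Lemma~\ref{lem:dual}.
\State Compute the walks $Z_j$ and the customers $v_j$ by Lemma~\ref{lem:walks}. Mark these customers.
\State For every $\kappa\in\cK$, compute both completions of Lemma~\ref{lem:complete}. Let $F$ be the cheapest.
\State Decompose $F$ into cycles. While a cycle remains, splice one into a walk $Z_j$ that shares a vertex with it. If $m=0$, start from the walk $(r)$.\label{line:splice}
\State Assign each marked customer $v$ to one walk $Z_j$ with $v_j=v$. Assign each other customer to one walk visiting it.
\State Apply Lemma~\ref{lem:part} to every walk, and return the resulting tours.
\end{algorithmic}
\end{algorithm}

Line~\ref{line:splice} can use all cycles because $B\cup F$ is connected. Each walk is assigned at most one marked customer. So the algorithm returns a feasible solution in polynomial time.

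\begin{lemma}\label{lem:master}
Suppose that the completion in \textsc{Round}$(\lambda,C)$ satisfies
\begin{equation}\label{eq:KC}
c(F)\le K\,c(x)+C\,(w-w_B)
\end{equation}
for some $K$. Then the returned solution has cost at most
\begin{equation}\label{eq:master}
(K+C)\,w+\bigl(K+\tfrac C2\bigr)\lambda h+\Bigl(\tfrac32-\bigl(\tfrac C2-1\bigr)\lambda\Bigr)\RLB .
\end{equation}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:part}, the cost is at most $c(B)+c(F)$ plus the two sums in \eqref{eq:walks}. Add \eqref{eq:walks} and \eqref{eq:KC}, and substitute $c(x)=w+\lambda h$.
\end{proof}

\begin{theorem}\label{thm:six}
For the asymmetric unsplittable CVRP, \textsc{Round}$(\frac32,4)$ returns a solution of cost at most $6\cdot\LP(1)\le6\cdot\OPT$.
\end{theorem}
\begin{proof}
By \eqref{eq:gf}, at least one of $\psi(2g_W)$ and $\psi(2f_W)$ is zero, so their sum is less than $1$. Averaging the two bounds of Lemma~\ref{lem:complete} for $\kappa=2$ and applying Lemma~\ref{lem:sum} gives \eqref{eq:KC} with $K=2$ and $C=4$. For $\lambda=\frac32$, the bound \eqref{eq:master} equals $6(w+h)$. This is at most $6\cdot\LP(1)$ by Lemma~\ref{lem:dual}(d).
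\end{proof}

\section{Further Improvements via Averaging}\label{sec4}

\subsection{Varying the Multiple of the LP Solution}

For $\kappa=2$, bypasses are most expensive when $g_W$ or $f_W$ is just below $\frac12$. A slightly larger $\kappa$ avoids these bypasses altogether.

\begin{lemma}\label{lem:avg}
For every $\theta\in(0,1]$, the completion chosen by Algorithm~\ref{alg} satisfies \eqref{eq:KC} with $K=2\theta e^{1/\theta-1}$ and $C=3+\theta$.
\end{lemma}
\begin{proof}
Given a real $\kappa\ge2$, let $\kappa'$ be the largest element of $\cK$ not exceeding $\kappa$. For $s\in\{g_W,f_W\}$, the inequality $\kappa s\ge1$ implies $\kappa's\ge1$. Hence $\psi(\kappa's)\le\psi(\kappa s)$. Averaging the two bounds of Lemma~\ref{lem:complete} for $\kappa'$ gives
\begin{equation}\label{eq:anykappa}
c(F)\le\kappa\,c(x)+\sum_{W\in\cW}\bigl(3+\psi(\kappa g_W)+\psi(\kappa f_W)\bigr)D_W\qquad\text{for all real }\kappa\ge2 .
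\end{equation}
Let $T=2e^{1/\theta-1}$. Choose $\kappa$ from the distribution with an atom of mass $\theta$ at $2$ and density $\theta/\kappa$ on $(2,T]$. The total mass is $\theta+\theta\ln(T/2)=1$, and $\mathbb E[\kappa]=2\theta+\theta(T-2)=K$. For $0<s<\frac12$,
\[
\mathbb E[\psi(\kappa s)]\le s\Bigl(2\theta+\int_2^{1/s}\theta\,d\kappa\Bigr)=\theta ,
\]
while $\psi(\kappa s)=0$ if $s=0$ or $s\ge\frac12$. By \eqref{eq:gf}, at most one of $g_W$ and $f_W$ is below $\frac12$. Taking expectations in \eqref{eq:anykappa} and applying Lemma~\ref{lem:sum} finishes the proof.
\end{proof}

\begin{theorem}\label{thm:atsp}
For the ATSP, and for the asymmetric unit-demand and splittable CVRP with demands not exceeding the capacity, a solution of cost at most $5.844\cdot\LP(1)\le5.844\cdot\OPT$ can be computed deterministically in polynomial time.
\end{theorem}
\begin{proof}
For these problems, ITP serves a set $U$ of customers on a closed walk $Z$ through $r$ at cost at most $c(Z)+\sum_{v\in U}d_v\Delta_v$ \citep{HR85}. Use it in place of Lemma~\ref{lem:part}, and replace both $\omega(s)$ and $\omega^*(s)$ by $s$ in Lemma~\ref{lem:walks}. Then \eqref{eq:walks} and \eqref{eq:master} hold with $1$ in place of $\frac32$.

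Take $\theta=\frac34$, so that $C=3.75$ and $K=\frac32e^{1/3}<2.094$. For $\lambda=\frac87$, the coefficient of $\RLB$ vanishes, and the coefficient of $h$ is less than $5$. The cost is thus at most $5.844\,(w+h)\le5.844\cdot\LP(1)$. For the ATSP, we concatenate the tours and shortcut.
\end{proof}

\subsection{Varying the Inflation of the Demands}

With these smaller values of $C$, the depot walks save less. For unsplittable demands we compensate by trying many values of $\lambda$. The analysis uses the fact that $\LP(\lambda)\ge\lambda\cdot\RLB$, while $h$ bounds the rate at which $\LP(\lambda)$ grows.

\begin{theorem}\label{thm:main}
For the asymmetric unsplittable CVRP with arbitrary capacity, a solution of cost at most $5.9\cdot\LP(1)\le5.9\cdot\OPT$ can be computed deterministically in polynomial time.
\end{theorem}
\begin{proof}
Let $q=1.01$ and $J=158$. Run \textsc{Round}$(q^i,3.8)$ for $i=1,\dots,J$, and return the cheapest solution. Let $\SOL$ be its cost. Write $\LP_i=\LP(q^i)$ for $0\le i\le J$, and let $h_i$ be the value of $h$ in run $i$.

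Apply Lemma~\ref{lem:avg} with $\theta=\frac45$. Since $\frac85e^{1/4}<2.055$, inequality \eqref{eq:KC} holds with $K=2.055$ and $C=3.8$. Let $A=K+C=5.855$. By Lemmas~\ref{lem:master} and~\ref{lem:dual}(d),
\[
\SOL\le A\cdot\LP_i-1.9\,q^ih_i+(1.5-0.9\,q^i)\,\RLB .
\]
Lemma~\ref{lem:dual}(d) also gives $\LP_i-\LP_{i-1}\le(q^i-q^{i-1})h_i$. Set $\Gamma=1.9q/(q-1)=191.9$ and $\eta=1-A/\Gamma$. Eliminating $h_i$ yields
\begin{equation}\label{eq:step}
\SOL\le\Gamma\,(\LP_{i-1}-\eta\,\LP_i)+(1.5-0.9\,q^i)\,\RLB .
\end{equation}
Define
\[
\beta\coloneqq0.9\cdot\frac{(1-\eta)q}{1-\eta q}=\frac{0.9A}{A-1.9}\in(1.3323,\,1.3324).
\]
Multiply \eqref{eq:step} by $(1-\eta)\eta^{i-1}$ and sum over $i=1,\dots,J$. The LP terms telescope, and we obtain
\[
(1-\eta^J)\,\SOL\le A\,(\LP_0-\eta^J\LP_J)+\Bigl(1.5\,(1-\eta^J)-\beta\bigl(1-(\eta q)^J\bigr)\Bigr)\RLB .
\]
By Lemma~\ref{lem:lb}, $\LP_J\ge q^J\RLB$. Therefore
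\[
(1-\eta^J)\,\SOL\le A\cdot\LP(1)+\Bigl(1.5\,(1-\eta^J)-\beta-(A-\beta)(\eta q)^J\Bigr)\RLB .
\]
We have $0.0074<\eta^J<0.0075$ and $q^J>4.8$, so $(\eta q)^J>0.0355$. The coefficient of $\RLB$ is thus less than $1.4889-1.3323-4.52\cdot0.0355<0$. Hence
\[
\SOL\le\frac{5.855}{0.9925}\cdot\LP(1)\le5.9\cdot\LP(1).\qedhere
\]
\end{proof}

\section{Conclusion}\label{sec5}

We have lowered the approximation ratio for the asymmetric unsplittable CVRP from about $13.91$ to $5.9$, with a deterministic algorithm that works for every capacity. The integrality ratio of the two-index LP lies between $2$ and $5.9$, where the lower bound already holds for the ATSP \citep{CGK06}. Its exact value remains open.

Two more specific questions remain. First, the bypasses in Lemma~\ref{lem:complete} are the only reason why our ATSP bound exceeds $5$, and we do not know how to avoid their cost. Second, our algorithm does not use an ATSP algorithm as a black box. The bound $\alpha+1.647$ of \citet{ZX26a} would be better than ours if $\alpha$ dropped below about $4.25$. It would be interesting to find a general reduction from the CVRP to the ATSP with a much smaller additive loss.

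\appendix
\section{Omitted Proofs}

\subsection{Proof of Lemma~\ref{lem:dual}}
\begin{proof}
Let $p(S)=\max\{1,\lambda d(S)\}$. The dual of \eqref{eq:lp} maximizes $\sum_Sp(S)y_S$ subject to $y\ge0$, $\pi_r=0$, and
\[
\sum_{S:\,(u,v)\in\delta^-(S)}y_S+\pi_v-\pi_u\le c(u,v)\qquad\text{for all arcs }(u,v).
\]
Among its optimal solutions, choose one minimizing $\sum_Sy_S|\delta^-(S)|$, where arcs are counted in the complete digraph.

The support of this solution is laminar. Otherwise, it contains $S$ and $T$ for which $S\cap T$, $S\setminus T$ and $T\setminus S$ are all nonempty. Subtract a small $\tau>0$ from $y_S$ and $y_T$, and add it to $y_{S\cap T}$ and $y_{S\cup T}$. No arc enters more of the sets $S\cap T,S\cup T$ than of the sets $S,T$, so feasibility is preserved. The objective does not decrease, because $d\ge0$ and $s\mapsto\max\{1,\lambda s\}$ is convex. The secondary objective decreases by $2\tau|S\setminus T||T\setminus S|>0$, a contradiction.

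To compute this solution, note that the vertices of the dual polytope have polynomial support and encoding length. For a sufficiently small $\varepsilon>0$ of polynomial encoding length, it therefore suffices to maximize $\sum_S(p(S)-\varepsilon|\delta^-(S)|)y_S$. The corresponding primal cut constraints are $(x+\varepsilon\mathbf 1)(\delta^-(S))\ge p(S)$, and they can be separated by minimum-cut computations. The ellipsoid method then gives an optimal dual solution with polynomial support \citep{GLS88}. It also gives an optimal solution $x$ of the unperturbed LP~\eqref{eq:lp}.

Put a set $S$ with $y_S>0$ into $\cL$ if $\lambda d(S)\le1$, and into $\cH$ otherwise. Complementary slackness gives (a). It also gives $c(u,v)=\ell(u,v)+\pi_v-\pi_u$ on $G$, which implies (c). Strong duality gives $\LP(\lambda)=w+\lambda h$. The dual constraints do not depend on $\lambda$, so weak duality gives
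\[
\LP(\lambda')\ge\sum_Sy_S\max\{1,\lambda'd(S)\}\ge w+\lambda'h .
\]

We obtain (b) as in \citet{TV22}. Process the light sets in order of nondecreasing size. For a set $L$, let $L'$ be a strongly connected component of $G[L]$ that no arc of $G[L]$ enters. Every arc of $G$ entering $L'$ also enters $L$. Since $x(\delta^-(L'))\ge1=x(\delta^-(L))$, the two sets are entered by exactly the same arcs of $G$. Replace $L$ by $L'$, adding the weights if two sets coincide. This preserves (a), $w$, $h$, and all lengths in $G$. The members of the family properly contained in $L$ are light and already strongly connected. Each is therefore contained in or disjoint from $L'$, so the family remains laminar.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:nice}}
\begin{proof}
Start with any $u$--$v$ path in $G[W]$. Process the light sets $L\subseteq W$ in order of nonincreasing size. If the path meets $L$, replace the part between its first and last vertices in $L$ by a path in $G[L]$, which exists by Lemma~\ref{lem:dual}(b). The result is a path whose vertices in $L$ are consecutive. Each set processed earlier contains $L$ or is disjoint from $L$, so its vertices remain consecutive. Light sets that contain $W$ or are disjoint from $W$ impose no condition.
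\end{proof}

\end{document}
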